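\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\def\CC{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\O{{\mathcal O}}
\def\cB{{\mathcal B}}
\def\cC{{\mathcal C}}
\def\cL{{\mathcal L}}
\def\cS{{\mathcal S}}
\def\cV{{\mathcal V}}
\def\eps{\varepsilon}
\def\Pic{\operatorname{Pic}}
\def\Spec{\operatorname{Spec}}

\begin{document}

\title{Regular components of Severi varieties on non-ruled surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be any smooth complex projective surface of nonnegative Kodaira dimension, and let $H$ be ample. We show that the Severi variety of irreducible $\delta$-nodal curves in $|mH|$ has a regular component for every $\delta\le \dim|mH|-c$, where $c$ does not depend on $m$. Regular components can only exist for $\delta\le\dim|mH|$, so this solves the existence problem for them up to a bounded number of values of $\delta$. The curves are obtained by lifting inseparable maps from positive characteristic.
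\end{abstract}

\maketitle

\section{Introduction}

Consider a line bundle $L$ on a smooth complex projective surface $S$. The irreducible curves in $|L|$ whose only singularities are $\delta$ nodes form a locally closed subscheme $V_{|L|,\delta}$, the \emph{Severi variety}. A component is \emph{regular} if the nodes of its general member impose independent conditions on $|L|$, that is, if it is generically smooth of codimension $\delta$. This forces $\delta\le\dim|L|$. Such nodes can be smoothed independently, so a regular component for one value of $\delta$ yields one for every smaller value. The \emph{existence problem}, formulated for arbitrary surfaces in the introduction of \cite{CC}, asks for which $\delta$ the Severi variety is nonempty. For regular components, the question is how close to $\dim|L|$ one can get.

The answer for $\PP^2$ goes back to Severi \cite{Se}; for blown-up planes see \cite{GLS}. The whole range $\delta\le\dim|L|$ is attained on the general member of several families of non-rational surfaces. Examples are K3 surfaces \cite{Ch}, primitively polarized abelian surfaces \cite{KLM}, and surfaces of degree $d\geq 4$ in $\PP^3$ with $L=\O(m)$, $m\ge d$. The last result is due to Chiantini and Ciliberto \cite{CC}. These theorems are proved by degenerating the surface, so they do not apply to a prescribed surface, such as a rigid one.

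Much less is known for arbitrary $S$. There are numerical criteria for regularity \cite{CS,Fl}, which presuppose the existence of the curves. One can construct curves with singularities at general points \cite{KT} (see also \cite{AH}), but each node then costs three conditions, which limits $\delta$ to about a third of $\dim|L|$. One can also pull back nodal plane curves by a general projection \cite[Ex.~1.2]{CC}, \cite[Thm.~5.4]{CR}. This gives curves in $|mH|$ with $\dim|mH|+O(m)$ nodes, but the error term is in general linear in $m$, of either sign, and the nodes need not impose independent conditions.

In this paper we determine the range of existence up to an additive constant, with no generality assumption on $S$.

\begin{thm}\label{thm:main}
Let $S$ be a smooth complex projective surface of nonnegative Kodaira dimension, and let $\cC\subset N^1(S)_\RR$ be a closed convex cone whose nonzero elements are ample. There is a constant $c=c(S,\cC)$ such that, for every line bundle $L$ with class in $\cC$, the Severi variety $V_{|L|,\delta}$ has a regular component for all
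\[ 0\le\delta\le\dim|L|-c. \]
\end{thm}

In particular one may take for $\cC$ the ray spanned by an ample class. Neither hypothesis can simply be dropped (Remark \ref{rem:sharp}). Our method does not decide the last $c$ values of $\delta$, and we do not estimate $c$.

Write $K$ for the canonical bundle. If $L$ has no higher cohomology, then $p_a(L)-\dim|L|=K\cdot L+2-\chi(\O_S)$. Hence the theorem has the following consequence.

\begin{cor}\label{cor:genus}
Let $S$ be as above and $H$ ample. There is a constant $c'$ such that, for $m\gg0$, the system $|mH|$ contains irreducible nodal curves of every geometric genus between $mK\cdot H+c'$ and $p_a(mH)$.
\end{cor}

In connection with Vojta's conjecture, Ciliberto and Roulleau \cite{CR} introduced the invariant $\Lambda_S=\limsup K\cdot C/(g(C)-1)$, taken over irreducible curves whose geometric genus tends to infinity. For $S$ of general type and $L$ very ample they proved $\Lambda_S\ge 2K\cdot L/(K\cdot L+3L^2)$. This bound exceeds $1$ on some surfaces, but it is at most $1/2$ when $K$ generates the group of numerical classes. Corollary \ref{cor:genus} gives $\Lambda_S\ge1$ for every surface of general type.

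Let us describe the proof. We need maps $f:\Gamma\to S$ of large degree for which $g(\Gamma)-1-\deg f^*K$ stays bounded. We reduce $S$ modulo a large prime $p$ and start from the Frobenius cover of a fixed curve, which has large degree and fixed genus. In general this map does not lift modulo $p^2$, but it has liftings with simple poles. We attach at each pole a curve of bounded degree, tangent to the polar direction. The poles can be chosen so that these conditions use up all the moduli of the attached curves. The resulting map lifts to characteristic zero, where it moves in a family of bounded dimension. This gives one curve for each large prime, and Schnirelmann's theorem lets us reach every class by gluing boundedly many of them.

Several ingredients come from other settings. Curves on K3 surfaces have been constructed by lifting from characteristic $p$ in \cite{BHT,LL,CGL}, and attaching curves to remove obstructions is the comb technique of \cite{KMM}. The torsor of Frobenius liftings and its connection are those of \cite{DI,OV}; for their use in semistability arguments, see \cite{La}.

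In \S\ref{sec:def} we collect the deformation theory that we need, including the gluing step. The auxiliary curves are introduced in \S\ref{sec:blocks}, and the liftings with poles are constructed in \S\ref{sec:frob}. The central step is the lifting to characteristic zero in \S\ref{sec:lift}. The proof is completed in \S\ref{sec:proof}.

\section{Deformations of maps to surfaces}\label{sec:def}

\subsection{Semiregularity}
Let $\Lambda$ be either $\CC$ or the ring $W$ of Witt vectors of $k=\overline{\mathbb F}_p$. Let $\cS$ be a smooth projective surface over $\Lambda$, with closed fibre $S_0$, and put $p_g=h^2(\O_{S_0})$ and $q=h^1(\O_{S_0})$. We assume that $\Pic_{\cS/\Lambda}$ is smooth over $\Lambda$ along its identity component. This is automatic over $\CC$.

\begin{defn}
A \emph{map} is a finite morphism $f:\Gamma\to S_0$, where $\Gamma$ is a projective nodal curve, possibly disconnected, whose components have geometric genus at least $2$. We set
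\[ \chi(f)=-\chi(\O_\Gamma)-\deg f^*K. \]
The map is \emph{birational} if the divisor $f_*\Gamma$ is reduced. It is \emph{semiregular} if it is unramified and $H^0(S_0,K)\to H^0(\Gamma,f^*K)$ is bijective.
\end{defn}

The number $\chi(f)$ is additive in disjoint unions and increases by one when two points are glued to a node. We denote by $R_f$ the complete local $\Lambda$-algebra prorepresenting the deformations of the pair $(\Gamma,f)$. If $f$ is unramified, its normal bundle is $N_f=\omega_\Gamma\otimes f^*K^{-1}$, so that
\[ \chi(N_f)=\chi(f),\qquad H^1(N_f)^\vee=H^0(f^*K). \]
In that case $H^0(N_f)$ is the space of first order deformations, and a section smooths a node to first order if and only if it does not vanish there.

The next lemma is a form of the semiregularity theorem, well known over $\CC$ \cite{Bl,KoT,Ni}. We give a proof that works over $W$ and for inseparable maps.

\begin{lemma}\label{lem:sr}
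Let $f$ be a map and $Z=f_*\Gamma$. Assume that
\begin{itemize}
\item[(a)] $Z$ is algebraically equivalent to the restriction of a line bundle on $\cS$;
\item[(b)] $Z$ has a component of multiplicity one that lies in no effective canonical divisor.
\end{itemize}
Then $R_f$ is a quotient of some $\Lambda[[X_1,\dots,X_l]]$ by an ideal with $l-\chi(f)-p_g$ generators. In particular, if $f$ is also semiregular, then $R_f$ is formally smooth over $\Lambda$ of relative dimension $\chi(f)+p_g$.
\end{lemma}

\begin{proof}
The deformation ring of $\Gamma$ is a power series ring over $\Lambda$ in $-3\chi(\O_\Gamma)$ variables. Relative to it, the deformations of $f$ have tangent space $H^0(f^*T_{S_0})$ and obstructions in $H^1(f^*T_{S_0})$. As usual, the number of equations is at most the dimension of any subspace containing all obstructions (cf.\ \cite[\S I.2]{Ko}). Since $-3\chi(\O_\Gamma)+\chi(f^*T_{S_0})=\chi(f)$, it suffices to find a surjection $H^1(f^*T_{S_0})\to H^2(\O_{S_0})$ that kills all obstructions.

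Let $f_\cB$ be a deformation over an Artin ring $\cB$. The sheaf $f_{\cB*}\O$ is flat over $\cB$, and its closed fibre is Cohen--Macaulay of dimension one. Locally it is therefore the cokernel of a square matrix. The determinants of these matrices define a relative Cartier divisor $Z_\cB$ lifting $Z$. This construction is local on $S_0$.

Let $\cB'\to\cB$ be a small extension with kernel $I$, and fix a lifting of the source curve. Let $f',f''$ be two liftings of $f_\cB$ over an affine open set $U\subset S_0$, differing by a section $v$ of $f^*T_{S_0}\otimes I$. Suppose that the matrix $P$ presents $f'_*\O$ with respect to generators $m_j$. Write
\[ \sum_j v(P_{ij})m_j=\sum_j Q_{ij}m_j,\qquad Q_{ij}\in\O_U\otimes I. \]
Then $P-Q$ presents $f''_*\O$. The two determinants differ by $\operatorname{tr}(\operatorname{adj}(P)Q)$, which is computed on the closed fibre. So there is a linear map of sheaves
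\[ \rho:f_*f^*T_{S_0}\longrightarrow\O_Z(Z), \]
depending only on $f$, such that the divisors of $f'$ and $f''$ differ by $\rho(v)$. Consequently $H^1(\rho)$ sends the obstruction to lifting $f_\cB$ to the obstruction to lifting $Z_\cB$. The coboundary $H^1(\O_Z(Z))\to H^2(\O_{S_0})$ sends the latter to the obstruction to lifting $\O(Z_\cB)$, which vanishes by (a) and our assumption on $\Pic$.

It remains to see that the composite is onto. Near a general point $z$ of the component in (b), the map $f$ is an isomorphism onto $Z$, and $\rho$ is the projection to the normal bundle. Thus the image of $H^1(\rho)$ contains the classes of all principal parts at $z$. A form in $H^0(K)=H^2(\O_{S_0})^\vee$ that has zero residue against all of them vanishes along that component, hence is zero.

If $f$ is semiregular, the tangent space has dimension $\chi(f)+p_g$, and the last assertion follows.
\end{proof}

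\subsection{Gluing over the complex numbers}
From now on $S$ is a smooth complex projective surface of nonnegative Kodaira dimension. In this subsection we adapt arguments of Arbarello and Cornalba \cite{AC}.

\begin{lemma}\label{lem:AC}
Let $f:\Gamma\to S$ be a birational map with smooth deformation space. Then a general deformation of $f$ is unramified at the smooth points of its source.
\end{lemma}

\begin{proof}
A birational map is determined by its image up to finitely many choices. So the morphism from the deformation space to the Hilbert scheme of $S$ has injective differential at a general point. Ramification at a smooth point would give a nonzero torsion section of the normal sheaf. This is a first order deformation that is trivial away from that point, and therefore does not move the image divisor.
\end{proof}

Recall that a line bundle is \emph{$j$-very ample} if its sections separate all subschemes of length $j+1$.

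\begin{prop}\label{prop:glue}
Let $f:\Gamma\to S$ be an unramified birational map, where $\Gamma$ has $b\ge0$ irreducible components and $h^0(f^*K)\le e$. Put $j=b(e+3)$. Let $G$ be a $(j+1)$-very ample line bundle such that $G$ and $L:=G(f_*\Gamma)$ have no higher cohomology.
\begin{itemize}
\item[(i)] There is a semiregular birational map $f'$ with smooth connected source, whose image lies in $|L|$ and moves when $f'$ is deformed, such that
\[ \chi(f')+p_g-q=\chi(f)+\dim|G|+j. \]
\item[(ii)] If $\Gamma$ is smooth, then $V_{|L|,\delta}$ has a regular component for
\[ \delta=\dim|L|-\chi(f)-\dim|G|-j. \]
\end{itemize}
\end{prop}

\begin{proof}
Put $Y=f(\Gamma)$. Let $Z$ range over the sets of at most three smooth points of $\Gamma$ lying over singular points of $Y$. For a node $x$, let $\Gamma^x$ be the normalization at $x$. The finitely many spaces $H^0(\Gamma,f^*K(Z))$ and $H^0(\Gamma^x,f^*K)$ have dimension at most $e+3$. Choose $e+3$ general points on each component of $\Gamma$. No nonzero element of these spaces vanishes at all $j$ points, and for $H^0(\Gamma,f^*K)$ this remains true if one point is omitted.

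A general $B\in|G|$ through the images of these points is smooth and meets $Y$ transversely. Gluing $B$ to $\Gamma$ at the $j$ points, we get an unramified birational map $f_1:\Gamma_1\to S$ with $\Gamma_1$ connected and
\[ \chi(f_1)+p_g-q=\chi(f)+\dim|G|+j. \]
As $G$ has no higher cohomology, $H^0(S,K)=H^0(B,K|_B)$. By subtracting a global form, a section on $\Gamma_1$ can thus be made to vanish on $B$, hence at the gluing points. It follows that
\[ H^0(\Gamma_1,f_1^*K(Z))=H^0(\Gamma_1^x,f_1^*K)=H^0(S,K) \]
for every $Z$ as above and every node $x$ of $\Gamma_1$. So $f_1$ is semiregular and, by duality, the evaluations
\begin{equation}\label{eq:ev}
H^0(N_{f_1})\longrightarrow N_{f_1}|_Z,\qquad H^0(N_{f_1})\longrightarrow N_{f_1}|_x
\end{equation}
are onto. By Lemma \ref{lem:sr}, the deformation space of $f_1$ is smooth.

The subspace $H^0(\O_B(B))\subset H^0(N_{f_1})$ of deformations moving only $B$ is killed by the maps \eqref{eq:ev}. It maps onto $H^1(\O_S)$ under the differential of the morphism to $\Pic(S)$. Hence the fibre $\cV$ of this morphism over $L$ is smooth at $f_1$, of dimension $\chi(f_1)+p_g-q\ge\dim|G|>0$, and the maps \eqref{eq:ev} remain surjective on its tangent space. In particular a general member $f'$ of $\cV$ has smooth source. This proves (i).

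Assume now that $\Gamma$ is smooth, and that the image $Y'$ of $f'$ is not nodal. Then the source of $f'$ contains either two points with the same image and the same tangent line, or three points with the same image. These points can be followed in the family, \'etale locally at a general point of $\cV$. At them, the values of a section of $N_{f'}$ tangent to $\cV$ are all induced by one tangent vector to $S$, the velocity of the singular point. So evaluation at these points is not surjective on the tangent space of $\cV$. Now specialize to $f_1$. The points stay distinct, because the maps are unramified, and their limits lie over a non-nodal singularity of $Y\cup B$. They therefore form one of the sets $Z$. This is a contradiction, since surjectivity is an open condition.

Thus $Y'$ is irreducible and nodal, say with $\delta$ nodes. The sections of $N_{f'}$ are the sections of $L|_{Y'}$ vanishing at the nodes, and those tangent to $\cV$ are the ones coming from $H^0(S,L)$. So the curves of $|L|$ through the nodes form a linear system of dimension
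\[ \chi(f')+p_g-q=\chi(L|_{Y'})-\delta+p_g-q=\dim|L|-\delta. \]
This proves (ii).
\end{proof}

\section{Interpolation along a fixed curve}\label{sec:blocks}

In this section and the next two, we fix an ample line bundle $H$ on $S$.

\subsection{Blocks}
Fix $d\gg0$. Then $dH$ is very ample and has no higher cohomology, so the inclusion of any irreducible curve $D\in|dH|$ with at most one node is semiregular. If we normalize the node, both $h^0$ and $\chi$ of the normal bundle drop by one, so the map remains semiregular. Using either a smooth or a one-nodal curve, we obtain a semiregular birational map $\phi:D\to S$, with $D$ smooth and connected, such that
\[ h^0(N_\phi)=2r>0 \]
is even. Let $u_1,\dots,u_{2r}\in D$ be general points. Since we are in characteristic zero, restriction gives isomorphisms
\begin{align}
H^0(N_\phi)&\simeq H^0(N_\phi|_{u_1+\dots+u_{2r}}),\label{eq:type1}\\
H^0(N_\phi)&\simeq H^0(N_\phi|_{2u_1+\dots+2u_r}),\label{eq:type2}
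\end{align}
and \eqref{eq:type2} holds for any $r$ of the points.

Fix $a\gg d$, and let $A\in|aH|$ be a general curve through the points $\phi(u_i)$. The variety of all choices $(u_1,\dots,u_{2r},A)$ is irreducible and dominates $|aH|$. So $A$ is a general member of $|aH|$; in particular it is smooth and transverse to $\phi$. Let $g$ be its genus, and put
\[ T=T_S|_A,\qquad \mu=K\cdot A=-\deg T\ge0. \]
Miyaoka's theorem \cite[Cor.~8.6]{Mi} states that the cotangent bundle of a non-uniruled projective manifold is nef on a general complete intersection curve of sufficiently large degree. Hence $T$ has no subbundle of positive degree. We distinguish two cases.

\smallskip
\emph{Case I: every line subbundle of $T$ has degree at most $-\mu/3$.} We put $T_+=0$ and $\beta=\lambda=\mu/3$.

\emph{Case II: there is a line subbundle $T_+\subset T$ of degree $-\lambda$, with $0\le\lambda<\mu/3$.} We put $\beta=(\mu-\lambda)/2$, so that $\beta>\lambda$.
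\smallskip

In both cases
\begin{equation}\label{eq:balance}
2\beta+\lambda=\mu.
\end{equation}
We write $\PP(T)$ for the bundle of lines in $T$.

\begin{defn}
A \emph{block} is a semiregular birational map $\phi:D\to S$, with $D$ smooth and connected, whose image is algebraically equivalent to $dH$, together with marked points $u_i$ mapping to distinct points of $A$.
\begin{itemize}
\item It has \emph{type 1} if there are $2r$ marked points, \eqref{eq:type1} holds, and none of the lines $d\phi(T_{u_i}D)$ lies in $T_+$. Its \emph{trace} is $(\phi(u_i))_i\in A^{2r}$.
\item It has \emph{type 2} if there are $r$ marked points and \eqref{eq:type2} holds. Its \emph{trace} is $(d\phi(T_{u_i}D))_i\in\PP(T)^r$.
\end{itemize}
\end{defn}

\begin{lemma}\label{lem:blocks}
There are nonempty varieties $B_1$ and $B_2$, parametrizing families of blocks of types 1 and 2, such that the trace maps $B_1\to A^{2r}$ and $B_2\to\PP(T)^r$ are \'etale.
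\end{lemma}

\begin{proof}
By Lemma \ref{lem:sr}, the deformation space of the map $\phi$ chosen above is smooth of dimension $2r$. By transversality, the points $u_i$ extend \'etale locally to sections mapping to $A$. A tangent vector killed by the differential of the trace is a section of $N_\phi$ vanishing on $u_1+\dots+u_{2r}$, respectively on $2u_1+\dots+2u_r$. It is zero by \eqref{eq:type1} and \eqref{eq:type2}. Finally, \eqref{eq:type2} shows that the tangent line at $u_i$ can be moved while $\phi(u_i)$ stays fixed. So the condition involving $T_+$ holds on a dense open set.
\end{proof}

\subsection{Reduction modulo $p$}\label{ss:red}
Fix $h>a$ such that $hH$ is $(p_g+1)$-very ample and has no higher cohomology. All the data chosen so far are defined over a finitely generated ring $R\subset\CC$. After localizing $R$, we may assume that it is \'etale over a polynomial ring over $\ZZ$, that $p_g$ and $q$ are constant on $\Spec R$, and that the Picard scheme is smooth along its identity component. We may also assume that the following constructible properties hold in every geometric fibre: the smoothness of $S$ and $A$, the condition defining Case I or II, the conditions on $hH$, and Lemma \ref{lem:blocks}.

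For every large prime $p$ there is a homomorphism $R\to k=\overline{\mathbb F}_p$. Lifting the images of the polynomial variables to algebraically independent elements of $W$, we obtain an injection $R\to W$. This gives a model $\cS$ over $W$, with closed fibre $S_0$. The algebraic closure of $\operatorname{Frac}W$ is isomorphic to $\CC$ as an $R$-algebra, so we may identify the geometric generic fibre of $\cS$ with $S$.

We keep the names $A$, $T$, $T_+$, $B_1$, $B_2$ for the reductions, and put $W_2=W/p^2$. The symbol $O(1)$ denotes a quantity bounded independently of $p$.

\section{Meromorphic liftings of Frobenius}\label{sec:frob}

Let $F:C\to A$ be the $k$-linear Frobenius morphism onto $A$. The curve $C$ is smooth of genus $g$. Let $f_C:C\to S_0$ be the induced map, and put
\[ V=F^*T=f_C^*T_{S_0},\qquad V_+=F^*T_+. \]
Choose a lifting $\widetilde C$ of $C$ over $W_2$. The local liftings of $f_C$ to morphisms $\widetilde C\to\cS$ form a torsor $\cL$ under $V$. Since $df_C=0$, a local lifting is unchanged by any automorphism of $\widetilde C$ that is the identity modulo $p$. Thus $\cL$ does not depend on the choice of $\widetilde C$, even locally. Let
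\[ 0\longrightarrow V\longrightarrow E\longrightarrow\O_C\longrightarrow0 \]
be the extension in which $\cL$ is the inverse image of $1$. Put $\overline E=E/V_+$ and $\overline V=V/V_+$. In both cases, $\overline E$ has slope $-p\beta$.

\begin{lemma}\label{lem:van}
If $M$ is a line bundle on $C$ with $\deg M\ge p\beta+6g$, then $H^1(\overline E\otimes M)=0$.
\end{lemma}

\begin{proof}
The differential of a local lifting $\tilde f$ is divisible by $p$. The formula $\nabla\tilde f=d\tilde f/p\in V\otimes\omega_C$ extends the canonical connection of $V=F^*T$ to a connection $\nabla$ on $E$. It preserves $V_+$, so it descends to $\overline E$. We claim that every proper nonzero $\nabla$-stable subbundle $E'\subset\overline E$ has slope at most $-p\beta$.

If $E'\subset\overline V$, then $E'$ is the pull-back of a subbundle of $T/T_+$, by Cartier descent \cite[Thm.~5.1]{Ka}. The claim then follows from the definition of the two cases.

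Otherwise, choose \'etale coordinates $X_1,X_2$ on $\cS$ near a general point of $A$, such that $A$ is given by $X_2=0$ in $S_0$. Then $f_C=(y^p,0)$ for a coordinate $y$ on $C$, and the same formula defines a lifting $\tilde f$. Generically, $E'$ contains the class of $\tilde f+v$ for some rational section $v$ of $V$. The frame $\partial/\partial X_1,\partial/\partial X_2$ of $V$ is horizontal. With $\partial=d/dy$ we get
\[ \nabla_\partial^{\,p}(\tilde f+v)=\partial^{p-1}(y^{p-1})\frac{\partial}{\partial X_1}=-\frac{\partial}{\partial X_1}. \]
So $E'$ contains the image of $F^*T_A$, where $\deg T_A=-\mu-A^2$. In Case II we have $T_A\ne T_+$ for degree reasons, which forces $E'=\overline E$, a contradiction. In Case I, the bundle $E'$ is an extension of a subsheaf of $\O_C$ by $F^*T_A$, so its slope is at most $-p(\mu+A^2)/2<-p\beta$. This proves the claim.

It follows that no proper step $E_i$ of the Harder--Narasimhan filtration of $\overline E$ is $\nabla$-stable. Hence the $\O_C$-linear map $E_i\to(\overline E/E_i)\otimes\omega_C$ induced by $\nabla$ is nonzero, and consecutive slopes differ by at most $2g-2$. There are at most three slopes, so all of them are at least $-p\beta-4g+4$. The lemma follows by Serre duality.
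\end{proof}

Suppose we are given distinct points $y_1,\dots,y_n\in C$, nonzero vectors $w_i\in V_{y_i}$, and a partition $\{1,\dots,n\}=I_1\sqcup I_2$. Extend each $w_i$ to a horizontal local section, and write $y$ for a local parameter at $y_i$. We let $V'\supset V$ be the vector bundle that agrees with $V$ on $C^\circ=C\setminus\{y_1,\dots,y_n\}$ and is given near $y_i$ by
\begin{equation}\label{eq:Vprime}
V'=\begin{cases} V+\O_C\cdot w_i/y^2 & \text{if } i\in I_1,\\ V(y_i)+\O_C\cdot w_i/y^2 & \text{if } i\in I_2.\end{cases}
\end{equation}

\begin{prop}\label{prop:poles}
For $p\gg0$ there exist $n>0$ distinct points $y_i\in C$, a section $\gamma$ of $\cL$ over $C^\circ$, and a collection of blocks on $S_0$ with pairwise distinct images, whose marked points are altogether $u_1,\dots,u_n$, with the following properties. Here $I_j$ is the set of indices of the marked points lying on blocks of type $j$, and $n_2=|I_2|$.
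\begin{itemize}
\item[(i)] $n=p\beta+O(1)$ and $n_2=p\lambda+O(1)$.
\item[(ii)] Near $y_i$, the section $\gamma$ is the sum of a regular section of $\cL$ and of $w_i/y$, with $0\ne w_i\in V_{y_i}$. The point $u_i$ maps to $F(y_i)$, and the tangent line of its block there is spanned by $w_i$.
\item[(iii)] $H^1(C,V')=0$.
\end{itemize}
\end{prop}

\begin{proof}
Let $n$ be the least multiple of $2r$ with $n\ge p\beta+6g+4r$, and let $M$ be a line bundle of degree $n$. By Lemma \ref{lem:van}, the sections of $\overline E\otimes M$ take arbitrary values on any effective divisor of degree at most $4r$. Let $\bar\sigma$ be a general section, and $s$ its image in $H^0(M)$. The vanishing of $\bar\sigma$ at a given point and the double vanishing of $s$ there are both conditions of codimension at least two. So $\bar\sigma$ vanishes nowhere, and $s$ has $n$ distinct zeros $y_1,\dots,y_n$. At these, $\bar\sigma$ takes values in $\overline V\otimes M$.

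For $l\le4r$, consider the variety parametrizing a section $\bar\sigma$ together with $l$ distinct ordered zeros of $s$. It is a vector bundle over an open subset of $C^l$, so it is irreducible, of dimension $h^0(\overline E\otimes M)$. It dominates the $l$-th power of the total space of $\overline V\otimes M$. A proper closed subset of it cannot dominate $H^0(\overline E\otimes M)$. Therefore:
\begin{itemize}
\item[$(*)$] given a dense open subset of this $l$-th power, the values of a general $\bar\sigma$ at \emph{every} $l$-tuple of distinct zeros of $s$ lie in it.
\end{itemize}

Let $U_1\subset A^{2r}$ and $U_2\subset\PP(T)^r$ be the images of $B_1$ and $B_2$, which are dense open sets. Only finitely many members of $B_j$ have a given trace, and the blocks with a given image have only finitely many traces. Hence:
\begin{itemize}
\item[$(**)$] given one trace, there are only finitely many traces of members of $B_1$ or $B_2$ that share their image with a member having the given trace.
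\end{itemize}

\emph{Case I.} Here $\overline E=E$. Put $\sigma=\bar\sigma$ and $I_1=\emptyset$, and divide the $y_i$ into groups of $r$. By $(*)$, the lines spanned by the $\sigma(y_i)$ in each group form the trace of a block of type 2. By $(**)$ and $(*)$ with $l=2r$, these blocks have distinct images.

\emph{Case II.} Let $n_2$ be the least multiple of $2r$ with $n_2\ge p\lambda+2g+2r$. Since $\lambda<\beta$, we have $n_2\le n$ for $p\gg0$. Choose $I_2$ of cardinality $n_2$. Divide it into groups of $r$, and divide its complement $I_1$ into groups of $2r$. By $(*)$ and $(**)$, the points $F(y_i)$ of each group of $I_1$ form the trace of a block of type 1, and these blocks have distinct images. By $(*)$ again, the points of each group of $I_2$ lie in the image of $U_2$ in $A^r$.

For $i\in I_1$, let $\ell_i\subset V_{y_i}$ be the tangent line of the corresponding block. It is complementary to $V_+$. We look for a lifting $\sigma\in H^0(E\otimes M)$ of $\bar\sigma$ such that $\sigma(y_i)\in\ell_i\otimes M$ for all $i\in I_1$. Such liftings exist locally, and they form a torsor under
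\[ V_+\otimes M\Bigl(-\sum_{i\in I_1}y_i\Bigr)\simeq V_+\Bigl(\sum_{i\in I_2}y_i\Bigr). \]
This line bundle has degree $n_2-p\lambda\ge2g+2r$. So global liftings exist. Moreover, at any $2r$ of the points indexed by $I_2$, the lines spanned by the $\sigma(y_i)$ can be chosen arbitrarily among the complements of $V_+$. For a general $\sigma$, each group of $I_2$ therefore gives the trace of a block of type 2, and by $(**)$ all the blocks have distinct images.

In both cases we put $\gamma=\sigma/s$. Then (i) and (ii) hold. It remains to prove (iii).

In Case I, let $Q=E/\sigma(M^{-1})$. The inclusion $V\to Q$ is an isomorphism on $C^\circ$. Near $y_i$ we have $Q=V+\O_C\cdot w_i/y$, because $\gamma$ maps to zero in $Q$. Thus $V'=Q(\sum y_i)\simeq Q\otimes M$ is a quotient of $E\otimes M$, and Lemma \ref{lem:van} applies.

In Case II, no $w_i$ lies in $V_+$, so there is an exact sequence
\[ 0\longrightarrow V_+\Bigl(\sum_{i\in I_2}y_i\Bigr)\longrightarrow V'\longrightarrow\overline V\Bigl(2\sum_{i=1}^ny_i\Bigr)\longrightarrow0. \]
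The two line bundles have degrees $n_2-p\lambda$ and $2n-2p\beta$. Both exceed $2g-2$.
\end{proof}

\section{Lifting to characteristic zero}\label{sec:lift}

We keep the data of Proposition \ref{prop:poles}. Let $B\in|hH|$ be a general curve on $S_0$. It is smooth, and it meets the union of $A$ and of the images of the blocks transversely. On a given block, no nonzero element of $H^0(S_0,K)$ vanishes at $p_g$ general points. The variety of pairs formed by $p_g$ general points of the block and a member of $|hH|$ through them is irreducible and dominates $|hH|$. So on each block we can choose $p_g$ points lying over $B$ at which no nonzero form vanishes simultaneously.

Let $\Delta$ be the curve obtained by gluing each block to $B$ at these $p_g$ points. If $p_g=0$, it is a disjoint union. The induced map $f_\Delta:\Delta\to S_0$ is semiregular: a section of $f_\Delta^*K$ is given by a global form on each component, and these forms must coincide. Each block contributes $\chi(\phi)+p_g=2r$ to $\chi(f_\Delta)$, and there are $(n+n_2)/2r$ blocks. Hence
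\[ N:=\chi(f_\Delta)+p_g=n+n_2+O(1). \]

Let $\Gamma$ be obtained from $C$ and $\Delta$ by gluing $y_i$ to $u_i$ for all $i$, and let $f:\Gamma\to S_0$ be the resulting map. Then
\begin{equation}\label{eq:chi}
\chi(f)+p_g=N+n+g-1-p\mu.
\end{equation}
By \eqref{eq:balance} and Proposition \ref{prop:poles}(i), we get
\begin{equation}\label{eq:bounded}
\chi(f)=O(1),\qquad f_*\Gamma\equiv(\alpha p+O(1))H,\qquad\text{where }\alpha=a+\frac{d(\beta+\lambda)}{2r}.
\end{equation}
The divisor $f_*\Gamma$ contains $A$ with multiplicity $p$ and its other components with multiplicity one. Both $f$ and $f_\Delta$ satisfy the hypotheses of Lemma \ref{lem:sr}, with $B$ as the component in (b).

\begin{prop}\label{prop:lift}
The map $f$ has a lifting over $W$ in which all the nodes $y_i$ are smoothed, and such that the first order deformations of the geometric generic fibre form a space of dimension at most $\chi(f)+p_g$.
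\end{prop}

\begin{proof}
Fix \'etale coordinates on $\cS$ near each point $F(y_i)$. We use them to write maps to $\cS$ locally as vector-valued functions, and to identify vectors with horizontal sections of $V$.

\smallskip
\emph{Step 1: deformations of $\Delta$.} By Lemma \ref{lem:sr}, the deformation space of the pointed map $(f_\Delta,u_1,\dots,u_n)$ is formally smooth over $W$, of relative dimension $N+n$. Each block can be moved on its own, since its transverse intersections with $B$ follow the motion. By \eqref{eq:type1} and \eqref{eq:type2}, the evaluation morphism from this deformation space to $\cS^n$ is therefore formally smooth.

\smallskip
\emph{Step 2: a lifting modulo $p^2$.} The section $\gamma$ is a lifting of $f_C|_{C^\circ}$ over $W_2$. Near $y_i$ it has the form $\xi_i(y)+pw_i/y$, with $\xi_i$ a regular lifting. By Step 1 we can lift $f_\Delta$ over $W_2$ so that $u_i$ maps to $\xi_i(0)$. In a suitable local parameter $u$ at $u_i$, this lifting reads $\xi_i(0)+\psi_i(u)$, with $\psi_i(0)=0$ and $\psi_i'(0)\equiv w_i \bmod p$.

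Consider the map $\xi_i(y)+\psi_i(u)$ on $\Spec W_2[[y,u]]/(yu-p)$. Where $y$ is invertible, it equals $\xi_i(y)+pw_i/y$. Where $u$ is invertible, it equals
\[ \xi_i(0)+p\,\xi_i'(0)/u+\psi_i(u)=\xi_i(0)+\psi_i(u), \]
because $\xi_i'\equiv0\bmod p$. By formal patching, we obtain a deformation of $(\Gamma,f)$ over $W_2$, that is, a homomorphism $\eta:R_f\to W_2$.

Identify the completed local ring of the universal curve at the node $y_i$ with $R_f[[y,u]]/(yu-t_i)$. By construction, $\eta(t_i)=p\tau_i$ for some units $\tau_i\in W$.

\smallskip
\emph{Step 3: the equations.} The ring $R_f/(p,t_1,\dots,t_n)$ parametrizes the deformations over $k$ in which the nodes $y_i$ persist. These induce deformations of $(C,f_C)$. The maximal ideal of the deformation ring of $(C,f_C)$ over $k$ is generated by
\[ e=3g-3+h^0(V) \]
elements. Lift their images to $z_1,\dots,z_e\in R_f$. After subtracting elements of $pW$, we may assume that $\eta(z_j)=0$. Put $R'=R_f/(z_1,\dots,z_e)$.

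The ring $R'/(p,t)$ parametrizes deformations of the points $y_i$ on the fixed curve $C$, together with deformations of $(f_\Delta,u_1,\dots,u_n)$ such that $u_i$ maps to $F(y_i)$. By Step 1 it is a power series ring $k[[x_1,\dots,x_N]]$. Hence $R'$ is a quotient of $W[[x_1,\dots,x_N,t_1,\dots,t_n]]$ by an ideal contained in $(p,t)$.

The number of variables minus the minimal number of relations is the same for all presentations of $R'$ over $W$. By Lemma \ref{lem:sr} it is at least $\chi(f)+p_g-e$. By \eqref{eq:chi} and Riemann--Roch, our ideal is therefore generated by
\begin{equation}\label{eq:count}
N+n-(\chi(f)+p_g-e)=p\mu+2g-2+h^0(V)=h^1(V)
\end{equation}
elements $\Phi_j$. Introduce new variables $\theta_i$ by setting $t_i=p(\tau_i+\theta_i)$. Then
\[ \Phi_j\bigl(x,p(\tau+\theta)\bigr)=p\,\Psi_j(x,\theta),\qquad\Psi_j\in W[[x,\theta]], \]
and the existence of $\eta$ shows that $\Psi_j(0)\equiv0\bmod p$.

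\begin{claim}\label{cl:rank}
The Jacobian matrix of the $\Psi_j$ at the origin has rank $h^1(V)$ modulo $p$.
\end{claim}

\begin{proof}[Proof of claim]
Write the universal map near the node $y_i$ as $\xi_i(y)+\psi_i(u)$, with $\psi_i(0)=0$. Let $v=(\dot x,\dot\theta)\in k^{N+n}$. The vector $\dot x$ defines a point of $R'/(p,t)$ with values in $k[\eps]$, where $\eps^2=0$. In this deformation, $y$ is a local equation of the displaced point $y_i$ on $C\times\Spec k[\eps]$. Let $\pi_i(v)$ be the principal part at $y_i$ of the coefficient of $\eps$ in
\begin{equation}\label{eq:pole}
(\tau_i+\eps\dot\theta_i)\,\psi_i'(0)/y.
\end{equation}
It is a principal part of a section of $V$, and it depends linearly on $v$. Let $\pi(v)\in H^1(C,V)$ be the class of $\sum_i\pi_i(v)$.

We first show that $\pi$ is surjective. At the closed point, $\tau_i\psi_i'(0)$ is a nonzero multiple of $w_i$. Varying the $\theta_i$ gives the principal parts $w_i/y$, and we may work modulo these. Since $dF=0$, we can move $y_i$ to first order while keeping $f_\Delta$ and the $u_i$ fixed. This gives $w_i/y^2$. By \eqref{eq:type2}, we can move a block of type 2 so that the images of its marked points stay fixed, while its tangent lines there vary arbitrarily. This gives all simple poles at the points indexed by $I_2$. Comparing with \eqref{eq:Vprime}, we see that the image of $\pi$ contains that of $H^0(V'/V)\to H^1(V)$. The latter map is onto, by Proposition \ref{prop:poles}(iii).

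Next, let $v$ be in the kernel of the Jacobian matrix modulo $p$. The substitution $(x,\theta)=\eps v$, with $v$ lifted to $W_2$, sends each $\Psi_j$ into $pW_2[\eps]$, and hence each $\Phi_j$ to zero. So it defines a deformation of $f$ over $W_2[\eps]$, which modulo $p$ induces the trivial deformation of $(C,f_C)$. Its restriction to $C^\circ$ is therefore a section $\gamma_0+\eps\gamma_1$ of $\cL$ over $C^\circ\times\Spec k[\eps]$, with $\gamma_1\in H^0(C^\circ,V)$. On the punctured formal neighbourhood of $y_i$ in $C$, the map equals
\[ \xi_i(y)+\psi_i(t_i/y)=\xi_i(y)+p(\tau_i+\eps\dot\theta_i)\,\psi_i'(0)/y, \]
where $\xi_i(y)$ is a regular section of $\cL$. By \eqref{eq:pole}, the rational section $\gamma_1$ has principal parts $\pi_i(v)$. Thus $\pi(v)=0$.

The kernel of the Jacobian matrix therefore has codimension at least $h^1(V)$. This is the number of rows, so the claim follows.
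\end{proof}

\emph{Step 4: conclusion.} By Claim \ref{cl:rank} and Hensel's lemma, the equations $\Psi_j=0$ have a solution with all $x_i,\theta_i\in pW$. It defines a homomorphism $R'\to W$ under which every $t_i$ is $p$ times a unit. The corresponding formal deformation is algebraizable, because $\omega_\Gamma$ is ample. At this point, the Jacobian matrix of the $\Phi_j$ with respect to $(x,t)$ has rank $h^1(V)$ over $\operatorname{Frac}W$. By \eqref{eq:count}, the tangent space to the generic fibre of $R'$ there has dimension $\chi(f)+p_g-e$. Since $R'$ is cut out of $R_f$ by $e$ equations, the proposition follows.
\end{proof}

We can now return to the complex surface $S$.

\begin{prop}\label{prop:primes}
For every sufficiently large prime $p$ there is a semiregular birational map $f_p:\Gamma_p\to S$, with $\Gamma_p$ smooth and connected, whose image moves when $f_p$ is deformed, and such that
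\[ \chi(f_p)=O(1),\qquad f_{p*}\Gamma_p\equiv(\alpha p+O(1))H. \]
\end{prop}

\begin{proof}
By \S\ref{ss:red}, the geometric generic fibre of the lifting in Proposition \ref{prop:lift} is a map $f':\Gamma'\to S$. It satisfies \eqref{eq:bounded}. All the nodes $y_i$ are smoothed, so $C$ and all the blocks lie in the specialization of a single irreducible component of $\Gamma'$. Hence $\Gamma'$ has at most two irreducible components.

The specialization of each component contains a curve whose image has multiplicity one in $f_*\Gamma$. So $f'$ is birational. It is unramified at the nodes of $\Gamma'$, since these specialize to nodes of $\Delta$. The image of the component whose specialization contains $B$ lies in no canonical divisor, since $B$ does not. Thus Lemma \ref{lem:sr} applies, and the deformation space of $f'$ has dimension at least $\chi(f')+p_g$. By Proposition \ref{prop:lift}, it is smooth of exactly this dimension.

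By Lemma \ref{lem:AC}, a general deformation $f''$ of $f'$ is unramified. It satisfies
\[ h^0(f''^*K)=h^0(N_{f''})-\chi(f'')=p_g. \]
We apply Proposition \ref{prop:glue}(i) to $f''$, with $b\le2$ and $e=p_g$, taking for $G$ a large multiple of $H$ independent of $p$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Choose ample line bundles $H_1,\dots,H_l$ such that $\cC\setminus\{0\}$ lies in the interior of the cone $\cC'$ that they span. Fix a norm on $N^1(S)_\RR$. We apply Proposition \ref{prop:primes} to each $H_i$, and call $\alpha_i>0$ the corresponding constant.

By Schnirelmann's theorem \cite{Sc}, there is an absolute constant $s$ such that every integer at least $2$ is a sum of at most $s$ primes. Given a class $z=\sum x_iH_i$ with real coefficients $x_i\ge0$, decompose in this way each of the integers $\lfloor x_i/\alpha_i\rfloor$ that is at least $2$. Discard the primes that are too small for Proposition \ref{prop:primes}; this changes the sums by a bounded amount. Let $f:\Gamma\to S$ be the disjoint union of the maps $f_p$ attached to the remaining primes and the respective $H_i$. Since their images move, we may take them to be distinct.

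Then $f$ is unramified and birational, and $\Gamma$ is smooth with at most $ls$ components. Moreover
\[ h^0(f^*K)\le lsp_g,\qquad\chi(f)\le c_1,\qquad\|z-f_*\Gamma\|\le c_1, \]
where $c_1$ does not depend on $z\in\cC'$.

Put $j_0=ls(lsp_g+3)$. Choose a line bundle $G_0$ so ample that every line bundle $G$ with $\|G-G_0\|\le c_1$ is $(j_0+1)$-very ample and has no higher cohomology. This is possible because the line bundles of norm at most $c_1$ form a bounded family. For the same reason, $\dim|G|$ is at most some constant $c_2$ for all such $G$.

Let $L$ be a line bundle with class in $\cC$. Apart from finitely many numerical classes, $L-K$ is ample and $z:=L-G_0$ lies in $\cC'$. Take the map $f$ attached to $z$, and put $G=L(-f_*\Gamma)$. Then $\|G-G_0\|\le c_1$, and $L$ has no higher cohomology by Kodaira vanishing. By Proposition \ref{prop:glue}(ii), the Severi variety $V_{|L|,\delta}$ has a regular component for some
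\[ \delta\ge\dim|L|-c_1-c_2-j_0. \]
Smoothing nodes independently gives regular components for all smaller values of $\delta$.

On the finitely many excluded numerical classes, $\dim|L|$ is bounded. For $c$ large enough, the statement is empty for them. This proves Theorem \ref{thm:main}. \qed

\begin{remark}\label{rem:sharp}
The theorem fails for $\PP^2$, where an irreducible curve of degree $m$ has at most $\dim|\O(m)|-(3m-1)$ nodes. It also fails if $\cC$ is replaced by the whole ample cone. Indeed, let $S=C_1\times C_2$ be a product of curves of positive genus, and let $L=\O_{C_1}(x)\boxtimes M$ with $\deg M\gg0$. Then $\dim|L|$ is arbitrarily large, but every member of $|L|$ has $\{x\}\times C_2$ as a proper component.
\end{remark}

\end{document}
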